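\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\cE{\mathcal E}\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\fA{\mathfrak A}\def\fB{\mathfrak B}\def\fC{\mathfrak C}\def\fL{\mathfrak L}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}
\DeclareMathOperator{\card}{card}

\begin{document}
\title[Derivative tests for exponential sums]{Derivative tests for exponential sums, of order four and of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L07, 11L15}
\keywords{Exponential sums, van der Corput's method, Weyl sums, Vinogradov's mean value theorem}

\begin{abstract}
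We show that the exponent $1/12$ in the fourth derivative test for exponential sums may be replaced by any number smaller than $1/12+1/3072$. When $k$ is large, we also replace the exponent $1/(k^2-k)$ in Heath-Brown's $k$th derivative estimate by $1/(k^2-6k/5+12)$.
\end{abstract}
\maketitle

\section{Introduction}
The best estimates for a long exponential sum that depend only on the size of the $k$th derivative of its phase come, for $k\ge 4$, from Vinogradov's mean value theorem. The sharp form of that theorem is now known (see \cite{BDG2016,Woo2016}), and Heath-Brown \cite{HB2017} derived from it a $k$th derivative test with exponent $1/(k(k-1))$. Since the mean value admits no further improvement, this exponent marks a natural barrier, and as far as we know it has not been passed for any $k$. In this paper we pass it for $k=4$, and for all large $k$. The gain comes from restricting the sum to arithmetic progressions of many different moduli, and proving that these restrictions draw on essentially disjoint parts of Vinogradov's integral.

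Let $k\ge 4$ and $N\ge 1$ be integers, and let $0<\lambda\le 1\le A$. We consider a function $f:[0,N]\to\R$ having $k$ continuous derivatives, and subject only to the condition
\begin{equation}\label{1.1}
\lambda\le f^{(k)}(x)\le A\lambda\quad (0\le x\le N).
\end{equation}
Writing $e(z)=e^{2\pi iz}$, we put $S=\sum_{1\le n\le N}e(f(n))$.

\begin{theorem}\label{th1}
Suppose that \eqref{1.1} holds with $k=4$. Then for each $\eps>0$, one has
$$S\ll (N+\lambda^{-1})\lambda^{\theta-\eps},\quad\text{where}\quad \theta=\frac1{12}+\frac1{3072}.$$
\end{theorem}

Thus $S\ll N\lambda^{\theta-\eps}$ as soon as $N\ge\lambda^{-1}$. The classical exponent of van der Corput in this problem is $1/14$ (see \cite[Theorem 2.8]{GK1991}). Robert and Sargos \cite{RS2002} raised it to $1/13$, asked how much further it might be improved, and proposed $1/12$ as a conjecture. The exponent $1/12$ was attained by Robert \cite[Theorem 10]{Rob2016}. It is also the case $k=4$ of the bound
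\begin{equation}\label{1.2}
S\ll N^{1+\eps}\bigl(\lambda^{1/(k(k-1))}+N^{-1/(k(k-1))}+N^{-2/(k(k-1))}\lambda^{-2/(k^2(k-1))}\bigr),
\end{equation}
established for all $k\ge 3$ in \cite[Theorem 1]{HB2017}. The first term here dominates when $N\ge\lambda^{-1}$. For large $k$ we obtain the following improvement.

\begin{theorem}\label{th2}
There is an absolute constant $k_0$ such that, whenever $k\ge k_0$ and \eqref{1.1} holds, one has
$$S\ll (N+\lambda^{-1})\lambda^{\theta},\quad\text{where}\quad \theta=\frac1{k^2-\frac65k+12}.$$
\end{theorem}

Small cap decoupling has been used to sharpen \eqref{1.2} in other regimes. Heath-Brown's appendix to \cite{DGW2020} treats shorter sums when $k=4$, and Wang \cite{Wan2026} obtains new exponent pairs from conditions on two consecutive derivatives. Our theorems concern instead the leading term of \eqref{1.2}, under the hypothesis \eqref{1.1} alone. We obtain nothing new when $5\le k<k_0$, and our value of $k_0$, which we have not tried to optimise, is very large.

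Both theorems rest on a mean value estimate for Weyl sums in which only the leading coefficient is averaged. Let $d\ge 3$ and $\T=\R/\Z$. We identify $\alpha\in\T^d$ with the polynomial $\alpha(x)=\alpha_1x+\ldots+\alpha_dx^d$, and for natural numbers $X$ we define the normalised sum
$$F(\alpha;X)=X^{-1}\sum_{0\le x<X}e(\alpha(x)).$$

\begin{theorem}\label{th3}
Suppose either that $d=3$ and $c=1/64$, or else that $d\ge 2^{51}$ and $c=1/5-11/d$. Put
$$\sigma=\frac{d+1+c}{d(d+1)}.$$
Let $\cU\subset\T^d$ be a set whose distinct elements $u,u'$ satisfy $\|u_d-u'_d\|\ge X^{-d}$. Then
\begin{equation}\label{1.3}
\sum_{u\in\cU}|F(u;X)|^2\ll X^{d-2\sigma+\eps}.
\end{equation}
\end{theorem}

On taking last coordinates $(v+t)X^{-d}$ $(0\le v<X^d)$ and integrating over $0\le t\le 1$, one deduces that
$$\int_0^1\sup_{\alpha_1,\ldots,\alpha_{d-1}}|F(\alpha;X)|^2\d\alpha_d\ll X^{\eps-2\sigma}.$$
Chen, Miao, Yuan and Zhao \cite[Theorem 1.2]{CMYZ2026} give this bound with $1/(d+1)$ in place of $\sigma$, and the same exponent occurs in the metric work of Chen and Shparlinski \cite{CS2021}. The estimate \eqref{1.2} corresponds to the exponent $1/d$, that is, to $c=0$.

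We begin the proof of Theorem \ref{th3} in \S2 by averaging over translations of the variable of summation. This device appears in Wooley's work \cite[Theorem 2.1]{Woo2012} and \cite[Lemma 3.1]{Woo2015}, and Hu \cite{Hu2026} has combined it with a reproducing kernel much as we do. Translations alone give $c=0$, so we average also over substitutions $x\mapsto r+Wx$. Amplification by affine substitutions goes back to Mordell \cite{Mor1932} and Burgess \cite{Bur1962}. In the present setting it meets two obstacles, both arising because the lower coefficients are arbitrary. First, different moduli $W$ might lead to the same polynomials. We exclude this in \S3 by an argument modelled on the familiar lower bound for the order of a graph of large girth. Second, a single modulus might merge many different polynomials. We deal with this by means of the Hal\'asz--Montgomery method, for $d=3$ in \S4, and for large $d$ in \S\S5 and 6. It is the second obstacle that we have not overcome in the intermediate degrees. Theorems \ref{th1} and \ref{th2} are deduced in \S7.

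The letter $\eps$ stands for an arbitrarily small positive number, not necessarily the same at each occurrence. Implicit constants may depend on $k$, $d$, $A$ and $\eps$, and $X$ is taken to be large in terms of these parameters. We write $\|\cdot\|$ for the distance to the nearest integer, and $D=d(d+1)/2$.

\section{Preliminary simplification of the mean value}
We first record the standard estimates that are needed. The sharp form of Vinogradov's mean value theorem \cite{BDG2016,Woo2016} states that
\begin{equation}\label{2.1}
\int_{\T^d}|F(\alpha;Y)|^{2D}\d\alpha\ll Y^{\eps-D}.
\end{equation}
Let $F^*(\alpha;Y)$ be the maximum of $Y^{-1}|\sum_{x\in I}e(\alpha(x))|$ over intervals $I\subseteq[0,Y)$, and put $\mathbf e=(1,0,\ldots,0)$. By orthogonality, one has
\begin{equation}\label{2.2}
F^*(\alpha;Y)\le\int_0^1|F(\alpha+t\mathbf e;Y)|\min\{Y,\|t\|^{-1}\}\d t .
\end{equation}
Hence there is a real number $t$ with $F^*(\alpha;Y)\ll|F(\alpha+t\mathbf e;Y)|\log(2Y)$. Also, by Minkowski's inequality, the bound \eqref{2.1} remains true with $F^*$ in place of $F$.

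We use the Hal\'asz--Montgomery method in Bombieri's form (see \cite[Chapter 1]{Mon1971}). This asserts that vectors $g,v_1,\ldots,v_n$ in an inner product space satisfy
\begin{equation}\label{2.3}
\sum_{i=1}^n|\langle g,v_i\rangle|^2\le\langle g,g\rangle\max_i\sum_{l=1}^n|\langle v_i,v_l\rangle|.
\end{equation}

Next we describe the substitutions. Put $\alpha^{[i]}(x)=\sum_{l\ge i}\binom li\alpha_lx^{l-i}$. When $W$ is a natural number and $0\le r<W$, let $\pi_{r,W}\alpha$ be the polynomial $\alpha(r+Wx)-\alpha(r)$, so that its $i$th coefficient is $W^i\alpha^{[i]}(r)$. Then $\pi_{r,W}$ is a surjective endomorphism of $\T^d$ whose kernel $K_{r,W}$ has order $W^D$. If we write $G(n)=\{\beta\in\T^d:n\beta=0\}$, then Taylor's formula shows that
$$G(W)\subseteq K_{r,W}\subseteq G(W^d).$$
Sorting the variable of summation into residue classes, we see that
\begin{equation}\label{2.4}
F(\alpha;WY)=W^{-1}\sum_{r=0}^{W-1}e(\alpha(r))F(\pi_{r,W}\alpha;Y).
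\end{equation}

\begin{lemma}\label{l2.1}
Let $q>d$ be prime, and let $\beta\in\T^d$ have order $q^\ell$. If $\ell=1$, then $|F(\beta;q)|\le dq^{-1/2}$. If $\ell\ge 2$, then $|F(\beta;q^\ell)|\le d/q$, and $\beta\in K_{r,q}$ for at most $d$ values of $r$.
\end{lemma}

\begin{proof}
Write $\beta(x)=g(x)/q^\ell$ with $g\in\Z[x]$. Since $q>d$, the polynomial $g'$ is non-zero modulo $q$. When $\ell=1$, the assertion is Weil's bound (see \cite[Chapter II]{Sch1976}). When $\ell\ge 2$, substitute $x=y+q^{\ell-1}z$. The sum over $z$ modulo $q$ vanishes unless $q\mid g'(y)$, and this gives the bound $d/q$. Finally, if $\beta\in K_{r,q}$, then $g'(r)/q^{\ell-1}\in\Z$, so that $q\mid g'(r)$.
\end{proof}

We now fix a set $\cU$ as in Theorem \ref{th3}. Put $\Delta=X^\eta$, where $0<\eta<10^{-4}$ is small enough that all of the powers of $\Delta$ occurring below can be absorbed into $X^\eps$. By dividing $\cU$ into $O(\Delta)$ subsets, we may suppose that
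\begin{equation}\label{2.5}
\|u_d-u_d'\|\ge 3\Delta X^{-d}\quad(u,u'\in\cU,\ u\ne u').
\end{equation}
For each natural number $n$, there are $O(X^{d-13/7}+n)$ elements $u\in\cU$ with $\|nu_d\|\le X^{-13/7}$. Summing over $n\le X^{8/7}$, we obtain $O(X^{d-5/7})$ elements in all. Since $2\sigma<5/7$, these make an acceptable contribution to \eqref{1.3}. We may therefore suppose also that
\begin{equation}\label{2.6}
\|nu_d\|>X^{-13/7}\quad(u\in\cU,\ 1\le n\le X^{8/7}).
\end{equation}

Let $u\in\cU$, and let $z$ be an integer with $0\le z<X$. The exponential sum over $z\le x<z+X$ having phase $u(x-z)-u(-z)$ has modulus $X|F(u;X)|$. By \eqref{2.2}, we can alter the linear coefficient of this phase so as to obtain $\alpha^{u,z}\in\T^d$ with
\begin{equation}\label{2.7}
|F(u;X)|\ll|F(\alpha^{u,z};2X)|\log X.
\end{equation}
As $d\ge 3$, the two highest coefficients are unaffected, and so
$$\alpha^{u,z}_d=u_d\quad\text{and}\quad\alpha^{u,z}_{d-1}=u_{d-1}-dzu_d.$$
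Define
$$\fB(u,z)=\{\alpha\in\T^d:\|\alpha_i-\alpha_i^{u,z}\|\le\Delta X^{-i}\ (1\le i\le d)\},$$
and let $\fB$ be the union of these boxes.

\begin{lemma}\label{l2.2}
The boxes $\fB(u,z)$ are disjoint. Moreover, if $1\le n\le X^{9/64}$, and $\alpha,\alpha'\in\fB$ satisfy $\alpha-\alpha'\in G(n)$ and $\alpha_d=\alpha'_d$, then $\alpha=\alpha'$.
\end{lemma}

\begin{proof}
Suppose that $\alpha\in\fB(u,z)$ and $\alpha'\in\fB(u',z')$ satisfy the stated conditions. By \eqref{2.5}, we have $u=u'$. The coefficients of degree $d-1$ then show that
$$\|nd(z-z')u_d\|\le 2n\Delta X^{1-d}\le X^{-13/7}.$$
Since $nd|z-z'|\le X^{8/7}$, it follows from \eqref{2.6} that $z=z'$. The case $n=1$ of this argument proves disjointness. In general we now have $\|\alpha_i-\alpha_i'\|<1/n$ for every $i$, whence $\alpha=\alpha'$.
\end{proof}

It is convenient to work with the measure $\d\mu=X^{D-d-1}\d\alpha$, for which
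\begin{equation}\label{2.8}
\mu(\fB(u,z))\ll X^{\eps-d-1}\quad\text{and}\quad\mu(\fB)\ll X^\eps.
\end{equation}
We put
$$\cI=\int_\fB|F(\alpha;2X)|^2\d\mu .$$

\begin{lemma}\label{l2.3}
One has $\sum_{u\in\cU}|F(u;X)|^2\ll X^\eps(X^d\cI+1)$.
\end{lemma}

\begin{proof}
Choose a Schwartz function $\psi$ with $\int_\R\psi(t)e(t\xi)\d t=1$ for $|\xi|\le 2^d$. Then
$$F(\alpha;2X)=\int_{\R^d}F(\alpha_1+t_1X^{-1},\ldots,\alpha_d+t_dX^{-d};2X)\prod_{i=1}^d\psi(t_i)\d t_1\cdots\d t_d.$$
By Cauchy's inequality and the rapid decay of $\psi$, it follows that
$$|F(\alpha^{u,z};2X)|^2\ll X^{d+1}\int_{\fB(u,z)}|F(\alpha;2X)|^2\d\mu+X^{-d}.$$
We substitute this into \eqref{2.7}, average over $z$ and sum over $u$. Since the boxes are disjoint, the lemma follows.
\end{proof}

Theorem \ref{th3} will therefore be proved once we have shown that
\begin{equation}\label{2.9}
\cI\ll X^{\eps-2\sigma}.
\end{equation}

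\section{Auxiliary estimates for dilated Weyl sums}
In this section we show that the images of $\fB$ under substitutions with different moduli hardly overlap. Let $j$ and $L$ be natural numbers, bounded in terms of $d$. Let $Q\ge 1$ satisfy $Q^j\le X^{1/2}$, and put $M=XQ^{-j}$. We take $\cP$ to be a set of pairwise coprime integers in $(Q,8Q]$, and $\cW$ to be a non-empty set of integers, each a product of $j$ distinct elements of $\cP$. Finally, we suppose that $0<\rho<1$ satisfies
\begin{equation}\label{3.1}
(\rho Q)^L\ge Q^{j(d+1)}|\cW|\log X,
\end{equation}
and we put
$$\kappa=\rho+Q^{4L}M^{2-d}.$$

A \emph{label} is a triple $(u,W,y)$, with $u\in\cU$, $W\in\cW$ and $y$ an integer satisfying $-W\lceil X/W\rceil\le y<W$. There are $O(X^{d+1}|\cW|)$ labels. We call $W$ the \emph{modulus} of the label, and we define its \emph{position} to be
$$\bigl(W^du_d,\ W^{d-1}(u_{d-1}+dyu_d)\bigr)\in\T^2.$$
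Divide $\T^2$ into $\lceil M^d\rceil$ equal \emph{columns} according to the first coordinate. Divide each column into $\lceil M^{d-1}\rceil$ equal \emph{cells} according to the second. A label is said to lie in the column and the cell that contain its position.

\begin{lemma}\label{l3.1}
The labels may be divided into regular and irregular ones, in such a way that the regular labels in any one cell have at most $2^L$ distinct moduli, and there are $O(\kappa X^{d+1}|\cW|)$ irregular labels.
\end{lemma}

\begin{proof}
For a given column and a given $W$, the condition that $W^du_d$ lie in the column confines $u_d$ to $W^d$ arcs of length at most $X^{-d}$. By \eqref{2.5}, it holds for at most $W^d$ elements $u\in\cU$. A column therefore contains $O(Q^{jd}X|\cW|)$ labels, and these give rise to $O(Q^{j(d+1)}|\cW|)$ triples $(u,W,y\bmod W)$.

Let $C$ be large in terms of $d$. We call the column with left endpoint $\Theta$ \emph{bad} if
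\begin{equation}\label{3.2}
\|n\Theta\|\le CQ^{2L}M^{1-d}\quad\text{for some integer $n$ with}\quad 1\le n\le CQ^{2L}M.
\end{equation}
Each $n$ accounts for $O(Q^{2L}M)$ columns, so there are $O(Q^{4L}M^2)$ bad columns. They contain $O(Q^{4L}M^{2-d}X^{d+1}|\cW|)$ labels, and we declare all of these irregular.

When $p\in\cP$ divides $W$, we define a \emph{$p$-line} to be a set of labels of the shape
$$\{(u,W,wW+y_0+sW/p):0\le s<p\},$$
where $w$ and $y_0$ are fixed integers with $0\le y_0<W/p$. Each label lies on exactly one $p$-line for each of the $j$ factors $p$ of its modulus, and each line lies within a single column. Starting with all the labels outside the bad columns, we carry out the following operations for as long as either is possible.
\begin{enumerate}
\item[(a)] If a $p$-line contains at least one, but fewer than $\rho p$, of the remaining labels, then declare these irregular and remove them.
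\item[(b)] If a cell contains some remaining labels, and fewer than $L$ elements of $\cP$ occur as factors of their moduli, then declare these labels regular and remove them.
\end{enumerate}
No line or cell is treated twice. Hence (a) removes $O(\rho X^{d+1}|\cW|)$ labels altogether, and the regular labels in a cell have at most $2^L$ moduli. It remains to show that no label survives.

Suppose that a label $\Lambda_0$ survives, and let $\Theta$ be the left endpoint of its column. We construct paths $\Lambda_0,\Lambda_1,\ldots,\Lambda_L$ of surviving labels in this column, together with distinct elements $p_1,\ldots,p_L$ of $\cP$. Suppose that the first $i-1$ steps have been made. Since (b) does not apply, the cell of $\Lambda_{i-1}$ contains a surviving label $(u,W,y)$ whose modulus has a factor $p_i\in\cP\setminus\{p_1,\ldots,p_{i-1}\}$. We fix one such label and factor, depending only on the steps already made. We then allow $\Lambda_i$ to be any surviving label $(u,W,y+s_iW/p_i)$ on the corresponding $p_i$-line. Since (a) does not apply, there are at least $\rho Q$ choices for $s_i$. These satisfy $|s_i|<p_i$, and are distinct modulo $p_i$. We thus obtain at least $(\rho Q)^L$ paths.

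To each path we attach the number $\zeta=s_1/p_1+\ldots+s_L/p_L$. Two different paths give numbers $\zeta,\zeta'$ with
\begin{equation}\label{3.3}
\zeta-\zeta'\notin\Z .
\end{equation}
Indeed, if they first diverge at step $i$, then $p_i=p_i'$ and $s_i\not\equiv s_i'\pmod{p_i}$. The earlier terms of $\zeta$ and $\zeta'$ agree, and the later ones have denominators coprime to $p_i$.

Regard each $u_d$ as a real number. The label chosen at step $i$ satisfies $W^du_d=\Theta+b_i+O(M^{-d})$, for some $b_i\in\Z$. Hence the second coordinates of the positions of $\Lambda_i$ and $\Lambda_{i-1}$ differ, modulo $1$, by
$$ds_i(\Theta+b_i)/p_i+O(M^{1-d}).$$
The total displacement along a path is therefore $d\Theta\zeta+\omega+O(M^{1-d})$, where $p_1\cdots p_L\,\omega\in\Z$.

By \eqref{3.1} and the first paragraph of the proof, there are two different paths ending at labels $(u,W,y)$ and $(u,W,y')$ with $y-y'=wW$, for an integer $w\ll M$. The second coordinates of these labels differ by $dwW^du_d$, which is $dw\Theta+O(M^{1-d})$ modulo $1$. Consequently
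$$\|d\Theta(\zeta-\zeta'-w)+\omega-\omega'\|\ll M^{1-d}.$$
We multiply by the integer $\Pi=p_1\cdots p_Lp_1'\cdots p_L'$, which is $O(Q^{2L})$. The number $n=d\,\Pi|\zeta-\zeta'-w|$ is an integer, non-zero by \eqref{3.3}, and it satisfies
$$n\ll Q^{2L}M\quad\text{and}\quad\|n\Theta\|\ll Q^{2L}M^{1-d}.$$
The implicit constants here are independent of $C$. Thus \eqref{3.2} holds and the column is bad, which is a contradiction.
\end{proof}

We next combine this separation property with Vinogradov's mean value theorem. Our use of H\"older's inequality follows \cite[\S2]{HB2017}. For each $W\in\cW$, let $Y_W$ be an integer with $X/W\le Y_W\le 2X/W$, and let $\fA_{r,W}$ $(0\le r<W)$ be Borel subsets of $\fB$. We write $\E$ for the averaging operator $|\cW|^{-1}\sum_{W\in\cW}W^{-1}\sum_{0\le r<W}$, and we put
\begin{align*}
\cE&=\E\int_{\fA_{r,W}}|F(\pi_{r,W}\alpha;Y_W)|^2\d\mu,\\
\cN&=\E\int_{\fA_{r,W}}\card\bigl(\fA_{r,W}\cap(\alpha+K_{r,W})\bigr)\d\mu .
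\end{align*}

\begin{lemma}\label{l3.2}
One has $\cE^D\ll X^{\eps-d-1}\cN\bigl(|\cW|^{-1}+\kappa^{D-2}\bigr)$.
\end{lemma}

\begin{proof}
Put $\Phi(\gamma)=F^*(\gamma;\lceil 2M\rceil)^2$. Then $|F(\gamma;Y_W)|^2\ll\Phi(\gamma)$, and from \eqref{2.1} and \eqref{2.2} we have
\begin{equation}\label{3.4}
Q^{-jD}\int_{\T^d}\Phi^D\d\mu\ll Q^{-jD}X^{D-d-1}M^{\eps-D}\ll X^{\eps-d-1}.
\end{equation}

Consider any Borel subsets $\fA'_{r,W}\subseteq\fA_{r,W}$, and let $\cE'$ be their contribution to $\cE$. Denote by $\nu(\gamma)=\nu_{r,W}(\gamma)$ the number of $\alpha\in\fA'_{r,W}$ with $\pi_{r,W}\alpha=\gamma$. For each non-negative Borel function $\phi$, one has
\begin{equation}\label{3.5}
\int_{\fA'_{r,W}}\phi(\pi_{r,W}\alpha)\d\mu=W^{-D}\int_{\T^d}\nu\phi\d\mu .
\end{equation}
We apply this with $\phi$ equal to $\Phi$, to $1$ and to $\nu$. Since $\nu\Phi=\nu^{1-2/D}(\nu^2)^{1/D}\Phi$, H\"older's inequality with respect to $\E\,W^{-D}\d\mu$ gives
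\begin{equation}\label{3.6}
(\cE')^D\ll\bigl(\E\,\mu(\fA'_{r,W})\bigr)^{D-2}\,\cN\;\E\,W^{-D}\int_{\pi_{r,W}\fA'_{r,W}}\Phi^D\d\mu .
\end{equation}

Given $r$ and $W$, we assign to each $\alpha\in\fB(u,z)$ the label $(u,W,r-z)$. First let $\fA'_{r,W}$ consist of those points of $\fA_{r,W}$ whose labels are irregular. For fixed $r$ and $W$, different boxes have different labels. Hence \eqref{2.8} and Lemma \ref{l3.1} show that $\E\,\mu(\fA'_{r,W})\ll\kappa X^\eps$. By \eqref{3.4} and \eqref{3.6}, we obtain
$$(\cE')^D\ll X^{\eps-d-1}\cN\kappa^{D-2}.$$

Next let $\fA'_{r,W}$ consist of the points with regular labels. When $\gamma=\pi_{r,W}\alpha$, we have
$$\gamma_d=W^d\alpha_d\quad\text{and}\quad\gamma_{d-1}=W^{d-1}(\alpha_{d-1}+dr\alpha_d).$$
These numbers differ from the two coordinates of the position of the label of $\alpha$ by $O(\Delta M^{-d})$ and $O(\Delta M^{1-d})$, respectively. Thus $\gamma$ confines that label to $O(\Delta^2)$ cells. By Lemma \ref{l3.1}, each $\gamma\in\T^d$ lies in $\bigcup_r\pi_{r,W}\fA'_{r,W}$ for only $O(\Delta^2)$ moduli $W$. The last factor in \eqref{3.6} is therefore $O(X^{\eps-d-1}|\cW|^{-1})$, by \eqref{3.4}, while the first is $O(X^\eps)$, by \eqref{2.8}. The lemma follows on adding the two contributions.
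\end{proof}

\section{The mean value estimate for cubic sums}
In this section we take $d=3$, so that $D=6$, and we put $P=X^{1/64}$. For each prime $q$ of order $P$ we shall use one of the moduli $q$ and $q^3$. If many large values of $F$ differ by polynomials with denominator $q^3$, then the sums over progressions modulo $q^3$ must be unusually large, and this compensates for the merging of polynomials. Otherwise, the modulus $q$ causes no essential loss.

In proving \eqref{2.9}, we may suppose that $\cI\ge X^{-1}$. By \eqref{2.8} and a dyadic dissection, there is a number $\tau\ge X^{-2/3}$ for which the set
$$\fL=\{\alpha\in\fB:|F(\alpha;2X)|\ge\tau\}$$
satisfies
\begin{equation}\label{4.1}
\tau^2\mu(\fL)\gg\cI/\log X.
\end{equation}
When $q$ is a prime with $P/2<q\le P$, let $X_q$ be the largest multiple of $q^3$ not exceeding $2X$. For $W\in\{q,q^3\}$, put $Y_W=X_q/W$ and
$$\Psi_W(\alpha)=W^{-1}\sum_{r=0}^{W-1}|F(\pi_{r,W}\alpha;Y_W)|^2.$$

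\begin{lemma}\label{l4.1}
For each prime $q$ with $P/2<q\le P$, there exist $W\in\{q,q^3\}$, a number $E$ with $1\le E\le q$, and a Borel set $\fA\subseteq\fL$ with $\mu(\fA)\gg\mu(\fL)/\log X$, such that every $\alpha\in\fA$ satisfies
$$\Psi_W(\alpha)\gg E\tau^2\quad\text{and}\quad W^{-1}\sum_{r=0}^{W-1}\card\bigl(\fA\cap(\alpha+K_{r,W})\bigr)\ll E^6.$$
\end{lemma}

\begin{proof}
Since $F(\alpha;X_q)=F(\alpha;2X)+O(q^3/X)$, we have $|F(\alpha;X_q)|\ge\tau/2$ on $\fL$. When $\beta\in G(W)$, it follows from \eqref{2.4} that
$$F(\alpha+\beta;X_q)=W^{-1}\sum_{r=0}^{W-1}e(\beta(r))\,e(\alpha(r))F(\pi_{r,W}\alpha;Y_W).$$
Hence, if $\beta^{(1)},\ldots,\beta^{(m)}\in G(W)$ and each $\alpha+\beta^{(i)}$ lies in $\fL$, then \eqref{2.3} gives
\begin{equation}\label{4.2}
m\tau^2\ll\Psi_W(\alpha)\max_i\sum_{l=1}^m|F(\beta^{(i)}-\beta^{(l)};W)|.
\end{equation}

For $\alpha\in\fL$, let $n(\alpha)=\card(\fL\cap(\alpha+G(q)))$. By Lemma \ref{l2.2}, the points counted here have distinct last coordinates, so that $1\le n(\alpha)\le q$. There is consequently an integer $n\le q$ for which the set $\fL'=\{\alpha\in\fL:n\le n(\alpha)<2n\}$ satisfies $\mu(\fL')\gg\mu(\fL)/\log X$. Let $\fL_1$ be the set of $\alpha\in\fL'$ for which $\fL'\cap(\alpha+G(q^3))$ meets at most $q$ cosets of $G(q)$, and put $\fL_2=\fL'\setminus\fL_1$.

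Suppose first that $\mu(\fL_1)\ge\mu(\fL_2)$. We take $W=q$, $E=n^{1/2}$ and $\fA=\fL_1$. For $\alpha\in\fA$, we apply \eqref{4.2} with $n$ distinct elements of $G(q)$. By Lemma \ref{l2.1}, we find that
$$\Psi_q(\alpha)\gg\frac{n\tau^2}{1+nq^{-1/2}}\gg n^{1/2}\tau^2.$$
Next, recall that $K_{r,q}\subseteq G(q^3)$. The set $\fA\cap(\alpha+G(q^3))$ has at most $2nq$ elements, of which at most $2n$ lie in $\alpha+G(q)$. By Lemma \ref{l2.1}, each of the others lies in $\alpha+K_{r,q}$ for at most $3$ values of $r$. The average number of elements of $\fA\cap(\alpha+K_{r,q})$ is thus at most $8n\le 8E^6$.

Suppose next that $\mu(\fL_1)<\mu(\fL_2)$. We take $W=q^3$, $E=q$ and $\fA=\fL_2$. For $\alpha\in\fA$, we may now apply \eqref{4.2} with $q$ elements of $G(q^3)$ that are distinct modulo $G(q)$. Their differences have order $q^2$ or $q^3$, so Lemma \ref{l2.1} shows that the maximum in \eqref{4.2} is at most $4$. Hence $\Psi_W(\alpha)\gg q\tau^2$.

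Finally, we have $K_{r,W}\subseteq G(W^3)$ and $W^3\le X^{9/64}$. By Lemma \ref{l2.2}, for each $b$ with $1\le b\le W^3$ there is at most one $\beta\in G(W^3)$ with $\beta_3=b/W^3$ and $\alpha+\beta\in\fB$. If this element lies in $K_{r,W}$, then $W^2\beta_2+3br/W\equiv 0\pmod 1$, and this holds for at most $(b,W)$ values of $r$. The average number of elements of $\fA\cap(\alpha+K_{r,W})$ is therefore at most
$$W^{-1}\sum_{b=1}^{W^3}(b,W)\le 4W^2=4E^6.$$
This completes the proof of the lemma.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th3} when $d=3$]
We apply Lemma \ref{l4.1} to each prime in $(P/2,P]$. By the prime number theorem and the pigeonhole principle, there are $\gg P(\log X)^{-2}$ of these primes for which the moduli $W$ are all primes or all cubes of primes, and for which the numbers $E$ lie in a single interval $[E_0,2E_0]$. Let $\cW=\cP$ be the set of the corresponding moduli, and take $\fA_{r,W}$ to be the set $\fA$ associated with $W$, for every $r$. In the notation of Lemma \ref{l3.2}, it follows from \eqref{4.1} and \eqref{2.8} that
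\begin{equation}\label{4.3}
\cE\gg E_0\cI(\log X)^{-2}\quad\text{and}\quad\cN\ll E_0^6X^\eps .
\end{equation}

We take $j=1$ and $\rho=P^{-1/4}$, and we note that $|\cW|\le P$ and $X=P^{64}$. If the moduli are primes, we put $Q=P/2$ and $L=7$. Then
$$(\rho Q)^L\gg P^{21/4},\quad Q^4|\cW|\le P^5\quad\text{and}\quad Q^{4L}M^{-1}\le P^{-35}.$$
If the moduli are cubes, we put $Q=P^3/8$ and $L=5$. Then
$$(\rho Q)^L\gg P^{55/4},\quad Q^4|\cW|\le P^{13}\quad\text{and}\quad Q^{4L}M^{-1}\le P^{-1}.$$
In either case \eqref{3.1} holds, and $\kappa^4\ll P^{-1}$. Lemma \ref{l3.2} and \eqref{4.3} now yield $\cI^6\ll X^{\eps-4}P^{-1}$. Since $12\sigma=4+1/64$, this is \eqref{2.9}.
\end{proof}

\section{Auxiliary estimates for sums of large degree}
When $d$ is large, the sums of interest are so close to their trivial bound that few of them can have phases differing by rational polynomials. We use this to show that one can pass to progressions modulo a prime without loss. In this section and the next we put $\ell_0=2^{46}$ and suppose that $d\ge 2^{51}$, so that $d\ge 30\ell_0$. Let $q$ be a prime that is large in terms of $d$, and let $Y$ be an integer with
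\begin{equation}\label{5.1}
q^{d/15}\le Y\le q^d.
\end{equation}

For $\beta\in G(q^d)$, let $h(\beta)$ be the least integer $h\ge 0$ such that $q^h\beta_i=0$ for $40\le i\le d$. We consider the subgroups
$$H=\{\beta\in G(q^d):h(\beta)\le\ell_0\}\quad\text{and}\quad G_0=G(q^{\ell_0}).$$
When $\beta\notin H$, we choose real representatives for its coefficients and put
$$g_\beta(x)=q^{h(\beta)}\beta^{[40]}(x).$$
This polynomial has integer coefficients. It is non-zero modulo $q$, because the binomial coefficients $\binom l{40}$ with $40\le l\le d$ are coprime to $q$. Both $h(\beta)$ and the reduction of $g_\beta$ modulo $q$ depend only on the coset $\beta+H$.

\begin{lemma}\label{l5.1}
If $\beta\in G(q^d)\setminus H$, or if $\beta\in G_0\setminus\{0\}$, then $F(\beta;Y)\ll q^{-1/2}$.
\end{lemma}

\begin{proof}
In the second case, the order of $\beta$ is at most $q^{\ell_0}\le Y^{1/2}$. We divide the range of summation into complete periods and apply Lemma \ref{l2.1}, incurring an error $O(Y^{-1/2})$.

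In the first case, write $h=h(\beta)$, $i=\lceil h/41\rceil$ and $v=h-40i$. Since $\ell_0<h\le d$, we have
$$2^{40}\le v\le i\le d/30.$$
Hence $Z=Yq^{-i}$ satisfies $q^v\le Y^{1/2}\le Z\le q^d$. Substitute $x=y+q^iz$ with $0\le y<q^i$, so that $z$ runs over an interval of $Z+O(1)$ integers. The coefficient of $z^l$ in $\beta(y+q^iz)$ is $q^{il}\beta^{[l]}(y)$. This is an integer when $l\ge 41$, and it equals $g_\beta(y)/q^v$ when $l=40$. If $q\nmid g_\beta(y)$, then Weyl's inequality \cite[Lemma 2.4]{Vau1997} in degree $40$ shows that the sum over $z$ is
$$\ll Z^{1+1/d}\bigl(q^{-v}+Z^{-1}+q^vZ^{-40}\bigr)^{2^{-39}}\ll Z^{1+1/d}q^{-2}\le Z/q.$$
The remaining values of $y$ form a proportion at most $d/q$ of the total. Thus $F(\beta;Y)\ll 1/q$.
\end{proof}

\begin{lemma}\label{l5.2}
Suppose that \eqref{5.1} holds and that $q\mid Y$. Then for every compact set $\fC\subseteq\T^d$, one has
$$\int_\fC|F(\alpha;Y)|^2\d\mu\ll q^{-D-1}\sum_{r=0}^{q-1}\int_{\pi_{r,q}\fC}|F(\gamma;Y/q)|^2\d\mu+q^{-2/5}\mu(\fC).$$
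\end{lemma}

\begin{proof}
We abbreviate $\pi_{r,q}$ to $\pi_r$, and $K_{r,q}$ to $K_r$. Fix a coset $\Gamma$ of $G(q^d)$ in $\T^d$, and let $\cL$ be the set of $\alpha\in\Gamma\cap\fC$ with $|F(\alpha;Y)|\ge q^{-1/5}$. We shall prove that
\begin{equation}\label{5.2}
\sum_{\alpha\in\cL}|F(\alpha;Y)|^2\ll q^{-1}\sum_{r=0}^{q-1}\sum_{\gamma\in\pi_r\cL}|F(\gamma;Y/q)|^2.
\end{equation}

Suppose that Lemma \ref{l5.1} applies to the difference of any two of a collection of $m$ distinct elements of $\cL$. We apply \eqref{2.3} to functions of $x\in[0,Y)\cap\Z$, with $g$ the constant function $1$, and obtain $mq^{-2/5}\le 1+O(mq^{-1/2})$. Thus $m\le 2q^{2/5}$. It follows that $\cL$ meets at most $2q^{2/5}$ cosets of $H$, and that it has at most $2q^{2/5}$ elements in any coset of $G_0$.

Given $\alpha\in\cL$, we say that $r$ is \emph{exceptional} for $\alpha$ if there exists $\alpha'\in\cL$ for which $\beta=\alpha'-\alpha$ lies in $K_r\setminus G_0$. Such an element $\beta$ cannot lie in $H$. For otherwise we would have $q^{\ell_0}\beta^{[l]}(r)=0$ for all $l\ge 1$, this following from $\beta\in K_r$ when $l<40$, and from $\beta\in H$ when $l\ge 40$. Taylor's formula would then give $\beta\in G_0$. Hence $h(\beta)>\ell_0$, and the relation $q^{40}\beta^{[40]}(r)=0$ implies that $q\mid g_\beta(r)$. This confines $r$ to at most $d$ values determined by the coset $\alpha'+H$. We conclude that each $\alpha\in\cL$ has at most $2dq^{2/5}$ exceptional residues.

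Consider now functions on the set of pairs $(r,\gamma)$ with $0\le r<q$ and $\gamma\in\pi_r\cL$, equipped with the inner product $\langle a,b\rangle=q^{-1}\sum a\overline b$. Put $g(r,\gamma)=F(\gamma;Y/q)$. For $\alpha\in\cL$, put $v_\alpha(r,\gamma)=e(-\alpha(r))$ if $\gamma=\pi_r\alpha$ and $r$ is not exceptional for $\alpha$, and put $v_\alpha(r,\gamma)=0$ otherwise. By \eqref{2.4}, we have
$$\langle g,v_\alpha\rangle=F(\alpha;Y)+O(q^{-3/5}),$$
whence $|F(\alpha;Y)|\le 2|\langle g,v_\alpha\rangle|$.

Plainly $\langle v_\alpha,v_\alpha\rangle\le 1$. When $\beta=\alpha'-\alpha\ne 0$, we have
$$\langle v_\alpha,v_{\alpha'}\rangle=q^{-1}\sum_re(\beta(r)),$$
where the sum is over those $r$ with $\beta\in K_r$ that are exceptional for neither $\alpha$ nor $\alpha'$. This sum is empty unless $\beta\in G_0$. If $\beta$ has order at least $q^2$, then by Lemma \ref{l2.1} it has at most $d$ terms. If $\beta$ has order $q$, then it is a complete sum with $O(q^{2/5})$ terms omitted, and by the same lemma it is $O(q^{1/2})$. Therefore
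$$\sum_{\alpha'\in\cL}|\langle v_\alpha,v_{\alpha'}\rangle|\le 1+O(q^{2/5}q^{-1/2})\ll 1,$$
and \eqref{5.2} follows from \eqref{2.3}.

Since $K_r$ is a subgroup of $G(q^d)$ of order $q^D$, the inner sum on the right of \eqref{5.2} is at most
$$q^{-D}\sum_{\substack{\alpha\in\Gamma\\ \pi_r\alpha\in\pi_r\fC}}|F(\pi_r\alpha;Y/q)|^2.$$
We integrate over the cosets $\Gamma$, recalling that $\pi_r$ preserves Haar measure. This bounds the contribution of the points with $|F(\alpha;Y)|\ge q^{-1/5}$ by the first term in the statement of the lemma. The other points contribute at most $q^{-2/5}\mu(\fC)$.
\end{proof}

\section{The mean value estimate for sums of large degree}
We now iterate Lemma \ref{l5.2}, so as to reach moduli of size nearly $X^{1/5}$.

\begin{proof}[The proof of Theorem \ref{th3} when $d\ge 2^{51}$]
Put
$$Q=X^{10/d},\quad j=\lfloor(d-5)/50\rfloor,\quad L=j(d+3)\quad\text{and}\quad\rho=X^{-1/D}.$$
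Let $\cP$ be the set of primes in $(Q,2Q]$, and let $\cW$ consist of all products of $j$ distinct elements of $\cP$. Then
\begin{equation}\label{6.1}
X^c\le Q^j\le X^{1/5}\quad\text{and}\quad Q^j(\log X)^{-j}\ll|\cW|\le Q^j.
\end{equation}

Let $W=q_1\cdots q_j\in\cW$, and put $Y_W=\lfloor 2X/W\rfloor$. We may replace $F(\alpha;2X)$ by $F(\alpha;WY_W)$ at the cost of an error $O(X^{-4/5})$. We then apply Lemma \ref{l5.2} with the primes $q_1,\ldots,q_j$ in turn. At each stage the length of the sum lies between $Y_W$ and $2X$, whereas $q_i^{d/15}\ll X^{2/3}$ and $q_i^d>X^{10}$, so that \eqref{5.1} is satisfied. Observe also that
$$\pi_{s,q}\circ\pi_{r,V}=\pi_{r+Vs,Vq}\quad\text{and}\quad\mu(\pi_{r,V}\fB)\le V^D\mu(\fB).$$
Each stage thus contributes an error $O(Q^{-2/5}\mu(\fB))$, and we deduce that
\begin{equation}\label{6.2}
\cI\ll W^{-D-1}\sum_{r=0}^{W-1}\int_{\pi_{r,W}\fB}|F(\gamma;Y_W)|^2\d\mu+X^{\eps-4/d}.
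\end{equation}

Since $\pi_{r,W}$ is a finite covering map, there is a Borel set $\fA_{r,W}\subseteq\fB$ that it maps bijectively onto $\pi_{r,W}\fB$. With this choice we have $\cN\le\mu(\fB)\ll X^\eps$. On applying \eqref{3.5} and averaging \eqref{6.2} over $W$, we find that
\begin{equation}\label{6.3}
\cI\ll\cE+X^{\eps-4/d}.
\end{equation}

It remains to check the hypotheses of \S3. We have $\rho=Q^{-1/(5(d+1))}$, so that $(\rho Q)^L\ge Q^{j(d+5/2)}$. In view of \eqref{6.1}, the condition \eqref{3.1} holds. Moreover, since $50j\le d-5$, we have
$$Q^{4L}M^{2-d}=Q^{5j(d+2)-d(d-2)/10}\le Q^{-1}\le\rho .$$
Hence $\kappa^{D-2}\ll X^{-1+2/D}\le Q^{-j}$. Lemma \ref{l3.2} and \eqref{6.1} now give $\cE^D\ll X^{\eps-d-1-c}$, or equivalently $\cE\ll X^{\eps-2\sigma}$. As $2\sigma\le 4/d$, the bound \eqref{2.9} follows from \eqref{6.3}. This completes the proof of Theorem \ref{th3}.
\end{proof}

\section{The derivative estimates}
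The passage from Weyl sums to a general phase is standard, and we follow the usual route through Taylor's theorem.

\begin{proof}[The proof of Theorems \ref{th1} and \ref{th2}]
Put $d=k-1$, and suppose that $d$, $c$ and $\sigma$ are as in Theorem \ref{th3}. We may assume that $\lambda$ is small, since otherwise the conclusions are trivial. Let $X=\lceil\lambda^{-1/k}\rceil$, so that $X^{-d}\le\lambda X\ll X^{-d}$. Apart from $O(X)$ terms, the sum $S$ is composed of blocks $a\le n<a+X$, where $a\equiv 1\pmod X$ and $1\le a\le N-X$.

For each such $a$, define $\alpha^{(a)}\in\T^d$ by $\alpha^{(a)}_i=f^{(i)}(a)/i!$. By Taylor's theorem, the function
$$f(a+x)-\sum_{i=0}^df^{(i)}(a)x^i/i!$$
has derivative $O(\lambda X^d)=O(X^{-1})$ on $[0,X]$. Partial summation and \eqref{2.2} therefore show that
$$\sum_{a\le n<a+X}e(f(n))\ll XF^*(\alpha^{(a)};X)\ll X|F(u^{(a)};X)|\log X,$$
where $u^{(a)}$ differs from $\alpha^{(a)}$ only in its linear coefficient.

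By \eqref{1.1}, the real number $f^{(d)}(a)/d!$ increases from one block to the next by an amount between $\lambda X/d!$ and $A\lambda X/d!$. We may thus divide the blocks into $O(1+N\lambda)$ runs, in each of which this number varies by at most $1/2$. Taking every $d!$-th block within a run, we obtain $O(1+N\lambda)$ families, in each of which the numbers $u^{(a)}_d$ are spaced at least $X^{-d}$ apart modulo $1$. A family has at most $X^d$ members. Hence, by Cauchy's inequality and Theorem \ref{th3}, we have
\begin{equation}\label{7.1}
S\ll X+(1+N\lambda)X^{d+1-\sigma+\eps}\ll(N+\lambda^{-1})\lambda^{\sigma/k-\eps}.
\end{equation}

When $k=4$, we have $\sigma/k=257/3072$, and Theorem \ref{th1} follows. When $k>2^{51}$, we have $c=1/5-11/(k-1)$, and so
$$\frac k\sigma=\frac{k^2(k-1)}{k+c}=k^2-(1+c)k+\frac{c(1+c)k}{k+c}<k^2-\frac65k+12.$$
Since this inequality is strict, Theorem \ref{th2} follows from \eqref{7.1} on taking $\eps$ sufficiently small.
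\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG2016} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{Bur1962} D. A. Burgess, \emph{On character sums and primitive roots}, Proc. London Math. Soc. (3) \textbf{12} (1962), 179--192.

\bibitem{CS2021} C. Chen and I. E. Shparlinski, \emph{New bounds of Weyl sums}, Int. Math. Res. Not. IMRN (2021), no. 11, 8451--8491.

\bibitem{CMYZ2026} X. Chen, C. Miao, J. Yuan and T. Zhao, \emph{Improved $L^p$ maximal estimates for higher-degree Weyl sums}, preprint, arXiv:2610.23379.

\bibitem{DGW2020} C. Demeter, L. Guth and H. Wang, \emph{Small cap decouplings}, with an appendix by D. R. Heath-Brown, Geom. Funct. Anal. \textbf{30} (2020), 989--1062.

\bibitem{GK1991} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, Cambridge, 1991.

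\bibitem{HB2017} D. R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 88--103.

\bibitem{Hu2026} X. Hu, \emph{Improved Weyl bounds on short intervals}, preprint, arXiv:2609.02478.

\bibitem{Mon1971} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. \textbf{227}, Springer, Berlin, 1971.

\bibitem{Mor1932} L. J. Mordell, \emph{On a sum analogous to a Gauss's sum}, Quart. J. Math. \textbf{3} (1932), 161--167.

\bibitem{Rob2016} O. Robert, \emph{On van der Corput's $k$-th derivative test for exponential sums}, Indag. Math. (N.S.) \textbf{27} (2016), 559--589.

\bibitem{RS2002} O. Robert and P. Sargos, \emph{A fourth derivative test for exponential sums}, Compositio Math. \textbf{130} (2002), 275--292.

\bibitem{Sch1976} W. M. Schmidt, \emph{Equations over finite fields. An elementary approach}, Lecture Notes in Math. \textbf{536}, Springer, Berlin, 1976.

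\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{Wan2026} X. Wang, \emph{A technical note on exponential sums and small cap decoupling}, preprint, arXiv:2611.41762.

\bibitem{Woo2012} T. D. Wooley, \emph{The asymptotic formula in Waring's problem}, Int. Math. Res. Not. IMRN (2012), no. 7, 1485--1504.

\bibitem{Woo2015} T. D. Wooley, \emph{Rational solutions of pairs of diagonal equations, one cubic and one quadratic}, Proc. London Math. Soc. (3) \textbf{110} (2015), 325--356.

\bibitem{Woo2016} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.

\end{thebibliography}
\end{document}
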